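# Erdős's conjecture on 3-uniform hypergraphs of large chromatic number

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for all sufficiently large $r$, every 3-uniform hypergraph that is not $r$-colourable has at least $\binom{2r+1}{3}$ edges, and that the complete hypergraph is the only extremal example. This settles the last open case of a 1979 conjecture of Erdős. The best previous lower bound was $(4/e^2-o(1))r^3$, while the true value is asymptotic to $\frac43r^3$.

## 1. Introduction

A $k$-graph is a $k$-uniform hypergraph. A set of vertices is *independent* if it contains no edge. A hypergraph is *$r$-colourable* if its vertices can be partitioned into $r$ independent sets. Let $m(k,r)$ be the least number of edges in a $k$-graph that is not $r$-colourable. The complete $k$-graph gives
$$m(k,r)\le\binom{(k-1)r+1}{k}.$$
Erdős [8] conjectured that equality holds whenever $r$ is large in terms of $k$.

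For $k=2$ this is elementary. Alon [2] disproved the conjecture for large $k$ using Turán numbers, and such constructions refute it for every $k\ge4$ (see [5, 6], and [1] for bounds when $k$ is large). The case $k=3$ remained open, and it is the first open problem listed in both [5] and [6].

Cherkashin and Petrov [6] proved that $L_3=\lim m(3,r)/r^3$ exists. The conjecture predicts $L_3=4/3$. Alon's lower bound gives $L_3\ge8/27$. The best previous bound we know of is Cherkashin's $L_3\ge4/e^2\approx0.541$ [5].

**Theorem 1.** *There is $r_0$ such that for all $r\ge r_0$,*
$$m(3,r)=\binom{2r+1}{3}.$$
*Up to isolated vertices, the complete 3-graph $K_{2r+1}^{(3)}$ is the only 3-graph with this many edges that is not $r$-colourable.*

In particular $L_3=4/3$. Some restriction on $r$ is necessary, since the Fano plane has $7<\binom53$ edges and is not 2-colourable. We do not compute $r_0$.

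### The method

Fox, Tidor and Zhang [10] bound the number of triangles in a graph of given chromatic number by deleting one independent set at a time. Each set is chosen to maximize a suitable weight. Turán's theorem, applied inside neighbourhoods, shows that each deletion destroys about as many triangles as it would in a complete graph. Nearly complete graphs are handled separately.

We carry this scheme over to the edges of a 3-graph. The weight of a vertex is its degree, and the Turán-type bound is applied inside vertex links. A colour class of $K_N^{(3)}$ meets about $N^2$ edges, so the statement we need is the following.

**Proposition 2.** *For every $\varepsilon>0$ there are $\delta\in(0,1)$ and $N_0\geq 2$ with the following property. Let $H$ be a 3-graph with $N^3/6$ edges, where $N\ge N_0$ is real. Then at least one of the following holds.*

*(a) Some independent set meets at least $(1+\delta)N^2$ edges.*

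*(b) There is a set $A_0$ with $|A_0|\le(1+\varepsilon)N$ and $\sum_{v\notin A_0}d(v)\le\varepsilon N^3$.*

Section 2 deduces Theorem 1, and Sections 3–6 prove Proposition 2. The main difficulty is that the degrees may be very unequal. We handle this with a sampling procedure (Lemma 9) that includes low-degree vertices without weakening the Turán bound for the others. The proof ends with finitely many evaluations of an explicit elementary function, which are tabulated in Section 6.

The *link* of a vertex $u$ is the graph of pairs $xy$ such that $uxy$ is an edge. It has $d(u)$ edges. Decimal constants are exact unless stated otherwise. We use two standard tools.

- **Harris's inequality** [11]. Decreasing events in a product of two-point probability spaces are positively correlated.
- **The local lemma** [9]. Suppose each of finitely many events has probability at most $p$ and is mutually independent of all but at most $D$ of the others. If $ep(D+1)\le1$, then with positive probability none occurs.

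## 2. Proposition 2 implies Theorem 1

The first lemma is a case of Erdős's matching theorem [7]. We include the short proof.

**Lemma 3.** *Let $0\le j\le r/100$. Let $F$ be a 3-graph on $n=2r+j$ vertices with at most $\binom{2r+1}3$ edges and no copy of $K^{(3)}_{2r+1}$. Then there are $j$ pairwise disjoint triples that are not edges of $F$.*

*Proof.* This is clear for $j\le1$. We use induction for $j\ge2$.

Suppose some vertex $v$ lies in more than $3jn$ non-edges. Take $j-1$ disjoint non-edges of $F-v$. At most $3(j-1)n$ triples through $v$ meet them, so we can add a non-edge through $v$.

Otherwise, suppose a maximal family of disjoint non-edges has size at most $j-1$. Its union meets every non-edge, so there are at most $9(j-1)jn<(j-1)r^2$ non-edges. But the number of non-edges is at least $\binom n3-\binom{2r+1}3\ge(j-1)\binom{2r+1}2$, a contradiction. ∎

**Lemma 4.** *Let $\varepsilon=10^{-5}$ and let $r$ be large. Suppose that $e(H)\le\binom{2r+1}3$, and that some set $A_0$ satisfies $|A_0|\le2(1+\varepsilon)r$ and $\sum_{v\notin A_0}d(v)\le8\varepsilon r^3$. Then $H$ is $r$-colourable or contains $K^{(3)}_{2r+1}$.*

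*Proof.* Assume $H$ contains no $K^{(3)}_{2r+1}$. Let $A$ be the set of vertices of degree at least $r^2/100$. Then $|A|\le|A_0|+800\varepsilon r\le2.01r$. If $|A|<2r$, enlarge $A$ to size $2r$, adding isolated vertices if necessary. Write $|A|=2r+j$.

By Lemma 3, $A$ contains $j$ disjoint non-edges. Split the other $2(r-j)$ vertices of $A$ into pairs uniformly at random. These triples and pairs form a proper $r$-colouring of $H[A]$.

Let $k=\lceil r/4\rceil$. Any $k$ prescribed pairs all occur with probability at most $r^{-k}$. So for $u\notin A$, the probability that at least $k$ of the random pairs lie in the link of $u$ is at most
$$\binom{d(u)}k r^{-k}\le(e/25)^k.$$
There are $O(r^3)$ non-isolated vertices. We can therefore fix the pairing so that, for every $u\notin A$, at least $r/2$ of the pairs lie outside the link of $u$.

Now give each $u\notin A$ the colour of one of those pairs, uniformly and independently. No edge with at most one vertex outside $A$ is monochromatic. Any other edge is monochromatic with probability at most $4/r^2$. It shares a vertex outside $A$ with at most $3r^2/100$ edges, itself included. Since $12e/100<1$, the local lemma gives a proper colouring. ∎

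*Proof of Theorem 1.* Take $\delta$ and $N_0$ from Proposition 2 with $\varepsilon=10^{-5}$. Let $r$ be large, and suppose that $H$ is not $r$-colourable and $e(H)\le\binom{2r+1}3$. It suffices to show that $H$ contains $K^{(3)}_{2r+1}$.

Put $H_0=H$ and write $e(H_i)=n_i^3/6$, so that $n_0<2r$. While $n_i\ge N_0$ and $H_i$ has an independent set meeting at least $(1+\delta)n_i^2$ edges, delete that set to obtain $H_{i+1}$. Then
$$n_{i+1}^3\le n_i^3-6(1+\delta)n_i^2\le\bigl(n_i-2(1+\delta)\bigr)^3.$$

Suppose the process stops at $H_t$, and put $r'=r-t$. Then
$$0\le n_t\le2r-2(1+\delta)t=2r'-2\delta t .$$
Hence $r'\ge\delta r/(1+\delta)$ is large. Since $H_t$ is not $r'$-colourable, we must have $n_t\ge N_0$. So $H_t$ satisfies alternative (b) of Proposition 2.

If $t\ge1$, then $e(H_t)\le(2r'-2\delta)^3/6<\binom{2r'+1}3$. Lemma 4 then shows that $H_t$ is $r'$-colourable, a contradiction. Thus $t=0$, and Lemma 4 gives the required copy of $K^{(3)}_{2r+1}$. ∎

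## 3. Setting up Proposition 2

Suppose Proposition 2 fails for some $\varepsilon>0$. Then there is a sequence of 3-graphs $H$ with $N\to\infty$ for which (b) fails and $M\le(1+o(1))N^2$. Here $M$ is the largest number of edges met by an independent set. All asymptotic notation refers to this sequence, and we pass to subsequences freely.

Let $s$ be the least multiple of $100$ with $2s\ge N$ and $4s^2\ge M+3s^{3/2}$. Then $2s=(1+o(1))N$. Define
$$w(v)=\frac{d(v)}{4s^2},\qquad w(X)=\sum_{v\in X}w(v),\qquad W(X)=\frac{w(X)}s.$$

The *codegree* of a pair is the number of edges containing it. Let $\sigma(X)$ be the sum of the codegrees of the pairs in $X$. Since $i\le1+\binom i2$ for $i=1,2,3$, every independent set $I$ satisfies
$$w(I)\le\frac{M+\sigma(I)}{4s^2}\le1+\frac{\sigma(I)}{4s^2}.\tag{1}$$
In particular, $w(v)\le1$ for every $v$.

Call a pair *bad* if its codegree exceeds $s^{3/2}$. Each vertex lies in at most $8\sqrt s$ bad pairs. By (1) and the choice of $s$,
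$$w(I)\le1\quad\text{if $I$ is independent, $|I|\le3$, and $I$ contains no bad pair.}\tag{2}$$

Any two vertices of weight greater than $1/2$ therefore form a bad pair, so there are $O(\sqrt s)$ such vertices. Set them aside, and let $V$ be the set of remaining vertices. All vertex sets below lie in $V$, while weights still refer to degrees in $H$. Since $3e(H)/(4s^3)=N^3/(8s^3)$,
$$1-o(1)\le W(V)\le1.\tag{3}$$

Add isolated vertices so that $|V|\ge3s$. List $V$ as $v_1,v_2,\dots$ in non-increasing order of weight, and put
$$\omega(x)=w(v_{\lceil xs\rceil}),\qquad a=\max\{w(v_1),\tfrac13\},\qquad b=\frac{1-a}2 .$$
Thus $1/3\le a\le1/2$.

Let $Z=\{v_1,\dots,v_{2s}\}$. Alternative (b) fails when $A_0$ consists of $Z$ and the vertices set aside. Hence
$$W(V\setminus Z)\text{ is bounded away from }0.\tag{4}$$

We will derive a contradiction from (1)–(4).

## 4. Restrictions on the heavy vertices

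**Lemma 5.** *If $1/2\le y\le z\le3$ and $a+\omega(y)+\omega(z)>1$, then $2yz-y^2\le8a+o(1)$, uniformly in $y$ and $z$.*

*Proof.* The hypothesis forces $a=w(v_1)$. Consider the triples $v_1v_iv_j$ with $2\le i<j$, $i\le ys$ and $j\le zs$. There are $(yz-y^2/2)s^2-O(s)$ of them, and each has weight greater than $1$. By (2), all but $O(s^{3/2})$ of them are edges. Since $d(v_1)=4as^2$, the lemma follows. ∎

Next we extend a pair to an independent set using a random ordering, in the manner of the Caro–Tuza bound [4]. For a pair $S\subseteq V$, a set $R\subseteq V\setminus S$ and a vertex $u\in R$, define
$$g_S(u)=\frac{|\{z\in R:\ xuz\in H\text{ for some }x\in S\}|}{s},\qquad
t_R(u)=\frac{|\{\{z,z'\}\subseteq R:\ uzz'\in H\}|}{s^2}.$$
Let $R_S$ be the set of $u\in R$ for which $S\cup\{u\}$ is not an edge.

**Lemma 6.** *Uniformly in $S$ and $R$,*
$$w(S)+\frac1s\sum_{u\in R_S}w(u)\Bigl(\frac98-0.36\,g_S(u)-0.27\,t_R(u)\Bigr)\le1+\frac{\sigma(S)}{4s^2}+o(1).$$

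*Proof.* Give the vertices of $R$ independent uniform labels in $[0,s]$, and give the vertices of $S$ negative labels. Put $L=s^{1/4}$. Keep $u\in R_S$ if its label is at most $L$ and it is not the vertex of largest label in any edge of $H[S\cup R]$. The kept vertices together with $S$ form an independent set $I$. Moreover,
$$\mathbb E\,\sigma(I)\le\sigma(S)+16s^2\frac Ls+3e(H)\frac{L^2}{s^2}=\sigma(S)+o(s^2).$$

Fix $u\in R_S$, and write $g=g_S(u)$ and $t=t_R(u)$. Given that $u$ has label $\xi\le L$, Harris's inequality shows that it is kept with probability at least
$$(1-\xi/s)^{gs}(1-\xi^2/s^2)^{ts^2}\ge\exp\bigl(-(1+o(1))(g\xi+t\xi^2)\bigr).$$

Apply the inequality $e^{-x}\ge e^{-x_0}(1+x_0-x)$ with $x_0=4\pi\xi^2/9$, and integrate over $0\le\xi\le L$. We have
$$\int_0^\infty(1+x_0)e^{-x_0}d\xi=\frac98,\qquad
\int_0^\infty\xi e^{-x_0}d\xi=\frac9{8\pi}<0.36,\qquad
\int_0^\infty\xi^2e^{-x_0}d\xi=\frac{27}{32\pi}<0.27.$$
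So $s\Pr(u\in I)\ge\frac98-0.36g-0.27t-o(1)$. Now take expectations in (1). ∎

**Lemma 7.** *For all sufficiently late members of the sequence:*

1. *$\omega(2)>0.05$.*
2. *If $a\ge0.4$, then $\omega(x)\le b$ for all $x>1.4$.*
3. *If $a\ge0.45$, then $\omega(x)\le b$ for all $x>1.25$.*

*Proof of part 1.* Suppose $\omega(2)\le0.05$ along a subsequence. Average Lemma 6 over a uniformly random pair $S\subseteq Z$, with $R=V\setminus Z$. Then $\mathbb E\,w(S)=W(Z)$ and $\mathbb E\,\sigma(S)=O(s)$.

For $u\in R$, let $t_is^2$ be the number of link pairs of $u$ in $V$ with exactly $i$ vertices in $R$. Then $t_0+t_1+t_2\le4w(u)\le0.2$. Also
$$\Pr(u\notin R_S)=(\tfrac12+o(1))t_0,\qquad \mathbb E\,g_S(u)\le t_1,\qquad t_R(u)=t_2.$$
The averaged coefficient of $w(u)/s$ is therefore at least $\frac98-\frac9{16}\cdot0.2-o(1)>1.01$. Hence $W(Z)+1.01\,W(R)\le1+o(1)$, which contradicts (3) and (4).

*Proof of parts 2 and 3.* Here $a=w(v_1)$. Let
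$$K=\{v\ne v_1:w(v)>b\},\qquad R=\{v:w(v)\le b\},\qquad \eta=|K|/s.$$
Suppose one of the two parts fails along a subsequence, and let $h$ be the average weight in $K$. We may assume that $a$, $\eta$ and $h$ converge. Their limits satisfy one of the following:

- Case A: $a\ge0.4$ and $\eta\ge1.4$.
- Case B: $a\ge0.45$ and $1.25\le\eta\le1.4$.

Let $\Gamma$ be the link of $v_1$. By (2), all but $o(s^2)$ pairs in $K$ belong to $\Gamma$. Therefore
$$e_\Gamma(K,R)+e_\Gamma(R)\le(4a-\eta^2/2+o(1))s^2.$$

Average Lemma 6 over $S=\{v_1,v\}$ with $v$ uniform in $K$. Then $\mathbb E\,w(S)=a+h$ and $\mathbb E\,\sigma(S)=O(s)$. For $u\in R$, let $t_1s^2$ be the number of link pairs of $u$ between $K$ and $R$. We have
$$\Pr(u\notin R_S)=\frac{|N_\Gamma(u)\cap K|}{\eta s},\qquad
\mathbb E\,g_S(u)\le\frac{|N_\Gamma(u)\cap R|}s+\frac{t_1}\eta,\qquad t_1+t_R(u)\le4b.$$
Also $w\le b$ on $R$, and $W(R)=1-\eta h+o(1)$. The limits therefore satisfy $b\le h\le a$, $\eta h\le1$, $\eta^2\le8a$, and
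$$a+h-1+(1-\eta h)\Bigl(\frac98-4b\max\Bigl\{0.27,\frac{0.36}\eta\Bigr\}\Bigr)-b\Bigl(4a-\frac{\eta^2}2\Bigr)\max\Bigl\{0.72,\frac9{8\eta}\Bigr\}\le0.\tag{5}$$
Put $\alpha=\frac12-a$.

**Case A.** Bound the two maxima in (5) by $0.27$ and $0.804$. This gives
$$a+h-1+(1-\eta h)(0.585+0.54a)-0.402(1-a)(4a-\eta^2/2)\le0.\tag{6}$$
The left side is strictly decreasing in $h$, because $1.4\cdot0.801>1$. Put $\beta=2-\eta$, so that $0\le\alpha\le0.1$ and $0\le\beta\le0.6$. At $h=a$, the left side equals
$$P=0.0255\beta+0.1005\beta^2+\alpha(0.514-1.929\beta+0.201\beta^2)+\alpha^2(0.528+0.54\beta).$$

The function $\tilde P=P-(0.528+0.54\beta)(\alpha-\beta/6)^2$ is at most $P$ and is affine in $\alpha$. At $\alpha=0$ it is at least $0.0255\beta$. At $\alpha=0.1$, writing $t=0.6-\beta$, we have
$$\tilde P\ge0.002896+0.01728t+0.1206t^2-0.852\,t^2/36>0.$$
So $P>0$ unless $\alpha=\beta=0$, in which case $P=0$. Thus (6) forces $\eta=2$ and $h=a=1/2$. But then $W(Z)\to1$, contradicting (4).

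**Case B.** Bound the first maximum in (5) by $0.288$. This gives
$$a+h-1+(1-\eta h)(0.549+0.576a)-\frac{9b}8\Bigl(\frac{4a}\eta-\frac\eta2\Bigr)\le0.$$
The left side is affine in $h$ and concave in $\eta$, so it is minimized at one of four corners. At these corners it has the following lower bounds.

| | $h=a$ | $h=b$ |
|---|---|---|
| $\eta=1.25$ | $0.0396-0.819\alpha+1.08\alpha^2$ | $0.0512-1.068\alpha+2.16\alpha^2$ |
| $\eta=1.4$ | $0.046-0.61\alpha$ | $0.089-1.07\alpha$ |

Each is decreasing on $0\le\alpha\le0.05$ and positive at $\alpha=0.05$. This is a contradiction. ∎

## 5. A Turán bound inside the links

The next lemma is a counting form of Turán's theorem. Its proof is the symmetrization argument of Zykov [12], as used by Bollobás [3].

**Lemma 8.** *Let $\sim$ be a symmetric relation on a finite probability space, and let $X_1,X_2,\dots$ be independent samples. Let $P_j$ be the probability that no two of $X_1,\dots,X_j$ are related, so that $P_0=P_1=1$. If $\rho>0$, $\Pr(X_1\sim X_2)\le\rho$ and $J\ge\max\{2,9/(4\rho)\}$, then*
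$$\sum_{j=0}^JP_j\ge\frac{1.23}{\sqrt\rho}+0.758.$$

*Proof.* Define $T(k)=\sum_{j=0}^k k(k-1)\cdots(k-j+1)/k^j$. We first show that
$$T(k)\ge1.23\sqrt k+0.758\qquad\text{for all integers }k\ge1.\tag{7}$$

Expanding the binomial gives $T(k)=k\int_0^\infty e^{-k(x-\ln(1+x))}dx$. Substitute $x=y+y^2/3$. Then $x-\ln(1+x)\le y^2/2$, as one sees by differentiating in $y$ and using $(1+y/3)(1+2y/3)\le1+y+y^2/3$. Hence
$$T(k)\ge k\int_0^\infty e^{-ky^2/2}(1+2y/3)\,dy=\sqrt{\pi k/2}+\frac23.$$
This proves (7) for $k\ge16$. For $k=1,\dots,15$, the values of $T(k)$, rounded down, are
$$2,\ 2.5,\ 2.8888,\ 3.2187,\ 3.510,\ 3.774,\ 4.018,\ 4.245,\ 4.458,\ 4.660,\ 4.852,\ 5.036,\ 5.212,\ 5.382,\ 5.545,$$
and each satisfies (7).

Put $\kappa=0.615\rho^{-3/2}$. It suffices to prove that
$$F:=\sum_{j=0}^JP_j+\kappa(1-P_2)\ge\frac{1.845}{\sqrt\rho}+0.758\tag{8}$$
for every finite probability space and every symmetric relation on it.

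We may assume the relation is reflexive. Indeed, split each point into $L$ equal copies, relate every copy to itself, and let $L\to\infty$. For a reflexive relation, $F$ is a multi-affine polynomial in the point masses, and no monomial involves two related points.

Choose a probability vector $x$ that minimizes $F$ and, subject to this, has the smallest support. Moving mass between two related points changes $F$ affinely, so no two points of the support are related. Hence $F$ is symmetric in the masses on the support. For two such points $i,i'$ with $x_i+x_{i'}$ fixed, $F$ has the form $C_0+C_1x_ix_{i'}$. Minimality of the support forces $C_1<0$, and hence $x_i=x_{i'}$. So $x$ is uniform on $k$ pairwise unrelated points, for some $k$.

If $k\le J$, then $F=T(k)+\kappa/k$, and (8) follows from (7) and the AM–GM inequality. If $k>J$, then $F\ge T(J)$, and (8) follows from (7) and $J\ge9/(4\rho)$. ∎

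From now on, set
$$c=0.4348<\frac{1.23}{\sqrt8},\qquad B=0.758.$$

**Lemma 9.** *Fix $0<\tau\le0.05$. Let $U=\{v\in V:w(v)>\tau\}$, $D=V\setminus U$ and $n=|U|/s$. Then $n\ge2$ and*
$$\frac cs\sum_{u\in U}\sqrt{w(u)}+\frac Bn W(U)+\gamma\,W(D)\le1+o(1),\qquad\text{where }\ \gamma=\frac c{2\sqrt\tau}-0.0605-\frac\tau2 .$$

*Proof.* By Lemma 7(1) and (3), we have $2\le n\le1/\tau$. Fix an integer $J\ge\tau^{-3}$.

For $i=1,\dots,J+1$, independently form a *block* $X_i=\{x_i\}\cup D_i$. Here $x_i$ is uniform in $U$, and $D_i$ contains each vertex of $D$ independently with probability $1/(2ns)$. Accept occurrences of vertices by these rules:

- Accept $x_1$ and $x_2$.
- For $j\ge2$, accept $x_{j+1}$ if $X_1\cup\dots\cup X_j$ contains no link pair of $x_{j+1}$.
- Accept $u\in D_j$ if $X_1\cup\dots\cup X_{\max\{j,2\}}$ contains no link pair of $u$.

Let $I$ be the set of vertices with an accepted occurrence.

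*The set $I$ is independent.* Order the occurrences as $x_1,x_2,D_1,D_2,x_3,D_3,x_4,\dots$. If three accepted occurrences formed an edge, the last of them would be neither $x_1$ nor $x_2$. The other two would lie in the union against which it was tested, so it would not have been accepted.

Any two given vertices are both sampled with probability $O(s^{-2})$. Hence $\mathbb E\,\sigma(I)=O(s)$, and (1) gives $\mathbb E\,w(I)\le1+o(1)$.

*Acceptance probabilities.* Fix $u\in V$. Call two blocks related if their union contains a link pair of $u$. A given pair lies in $X_1\cup X_2$ with probability at most
$$\frac2{(ns)^2},\qquad\frac2{ns}\cdot\frac1{ns},\qquad\text{or}\qquad\frac1{(ns)^2},$$
according as it has two, one or no vertices in $U$. This is the reason for sampling $D$ at half rate. It follows that
$$\Pr(X_1\sim X_2)\le\frac{2d(u)}{(ns)^2}=\frac{8w(u)}{n^2}.$$

For $j\ge2$, the number $P_j$ of Lemma 8 is exactly the probability that $X_1\cup\dots\cup X_j$ contains no link pair of $u$. Also, $\Pr(u\in I)$ differs from the expected number of accepted occurrences of $u$ by $O(s^{-2})$.

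If $u\in U$, apply Lemma 8 with $\rho=8w(u)/n^2\ge8\tau^3$. This gives
$$s\Pr(u\in I)+o(1)=\frac1n\sum_{j=0}^JP_j\ge\frac c{\sqrt{w(u)}}+\frac Bn.$$

If $u\in D$, the event $u\in D_j$ is independent of the acceptance test, because link pairs of $u$ do not contain $u$. Apply Lemma 8 with $\rho=8\tau/n^2$, and use $P_2\ge1-\rho$. This gives
$$s\Pr(u\in I)+o(1)\ge\frac1{2n}\Bigl(P_2+\sum_{j=2}^JP_j\Bigr)\ge\frac1{2n}\Bigl(\frac{1.23}{\sqrt\rho}-0.242-\rho\Bigr)\ge\gamma,$$
where the last step uses $n\ge2$.

Multiply these bounds by $w(u)/s$ and sum over $u$. ∎

We now remove $n$ from this inequality. For parameters $m>0$ and $\theta\ge0$, define the concave function
$$G(x)=c\sqrt x-\frac B{m^2}-\Bigl(1+\theta-\frac{2B}m\Bigr)x,\tag{9}$$
and put $\theta^*=\gamma+2B/m^2-1$.

**Corollary 10.** *If $\theta\le\theta^*$, then*
$$\theta+\frac1s\sum_{u\in U}G(w(u))\le o(1).$$

*Proof.* We have $1/n\ge2/m-n/m^2$. By (3) and $n\ge2$, we also have $nW(U)\le n-2W(D)$. Thus
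$$\frac BnW(U)\ge\frac{2B}mW(U)-\frac{Bn}{m^2}+\frac{2B}{m^2}W(D).$$
Substituting in Lemma 9 gives
$$\frac1s\sum_{u\in U}G(w(u))+(1+\theta)W(U)+(1+\theta^*)W(D)\le1+o(1).$$
Now use $\theta\le\theta^*$ and (3). ∎

## 6. Completing the proof of Proposition 2

We show that Corollary 10 is incompatible with Lemmas 5 and 7. The cases depend on $a$ and on $\lambda=\omega(3)$. By (3), $\lambda\le1/3$.

### Parameters

We use four sets of parameters. Each includes a number $q$, which will be an upper bound for $\lambda$. The last three columns are rounded down.

| Set | $m$ | $\theta$ | $\tau$ | $q$ | $\theta^*$ | $10^5G(\tau)$ | $10^5G(q)$ |
|---|---|---|---|---|---|---|---|
| 1 | 3.3 | 0 | 0.05 | 1/3 | 0.0259 | 58 | 122 |
| 2 | 3.5 | 0.09 | 0.043 | 0.2 | 0.0901 | 3 | 119 |
| 3 | 4 | 0.25 | 0.03 | 0.11 | 0.2744 | 180 | 102 |
| 4 | 4.6 | 0.55 | 0.019 | 0.05 | 0.5788 | 92 | 38 |

In each set $\theta\le\theta^*$, so Corollary 10 applies. By concavity, $G\ge0$ on $[\tau,q]$.

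We divide the values of $a$ into three ranges $[a_0,a_1]$. Each range comes with three points $y_1<y_2\le y_3$.

| Range | $[a_0,a_1]$ | $y_1$ | $y_2$ | $y_3$ | $6y_1-y_1^2$ | $2y_2y_3-y_2^2$ |
|---|---|---|---|---|---|---|
| I | $[1/3,\,0.4]$ | 0.6 | 1.8 | 1.8 | 3.24 | 3.24 |
| II | $[0.4,\,0.45]$ | 0.68 | 1.4 | 2 | 3.6176 | 3.64 |
| III | $[0.45,\,0.5]$ | 0.77 | 1.25 | 2.23 | 4.0271 | 4.0125 |

For $0\le t\le1$, let $y(t)=y_1+t(y_2-y_1)$ and $z(t)=3-t(3-y_3)$. The function $2y(t)z(t)-y(t)^2$ is concave in $t$. Its endpoint values are the last two columns, and both exceed $8a_1$. By Lemma 5, all sufficiently late members of the sequence satisfy
$$a+\omega(y(t))+\omega(z(t))\le1\qquad(0\le t\le1).\tag{10}$$
By Lemma 7, they also satisfy
$$\omega(x)\le b\qquad(y_2<x\le y_3).\tag{11}$$
In Range I, condition (11) is vacuous.

Each row of the table at the end of this section specifies a range for $a$, an interval $[p,q]$ for $\lambda$, and a parameter set. The rows cover all possible pairs $(a,\lambda)$, so we may assume that one row applies to the whole sequence. In every row, either $p=0$ or $p>\tau$.

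### Reduction to the corners of a polygon

Put $G_0=G(p)$ if $p>0$, and $G_0=0$ if $p=0$. Define
$$\widehat G(x)=\begin{cases}G_0,&x\le\max\{p,\tau\},\\ \min\{G_0,G(x)\},&x>\max\{p,\tau\}.\end{cases}$$
Since $G$ is concave and $G(\max\{p,\tau\})\ge G_0$, the function $\widehat G$ is concave and non-increasing.

A vertex of $U$ beyond the first $3s$ has weight in $[\tau,q]$, where $G\ge0$. If $p>0$, the first $3s$ vertices all lie in $U$ and have weight at least $p$. If $p=0$, then $\widehat G$ vanishes at the weight of every vertex outside $U$. In either case, Corollary 10 gives
$$\theta+\int_0^3\widehat G(\omega(x))\,dx\le o(1).\tag{12}$$

Define
$$\Psi(a,h,l)=\theta+y_1\widehat G(a)+(y_2-y_1)\widehat G(h)+(y_3-y_2)\widehat G\Bigl(\frac{1-a}2\Bigr)+(3-y_3)\widehat G(l).$$
Split the integral in (12) at $y_1,y_2,y_3$. Using $\omega\le a$ on the first part and (11) on the third, we obtain
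$$\int_0^1\Psi\bigl(a,\omega(y(t)),\omega(z(t))\bigr)\,dt\le o(1).\tag{13}$$

Each triple $(a,h,l)$ in (13) satisfies $a\ge h\ge l\ge p$, and (10) gives $a+h+l\le1$. Since $3a\ge1$, we can move $(h,l)$ along the segment towards $(a,a)$ until $a+h+l=1$. This does not increase $\Psi$. So the integrand in (13) is at least the minimum of $\Psi$ on the polygon
$$a_0\le a\le a_1,\qquad\max\{p,1-2a\}\le l\le\frac{1-a}2,\qquad h=1-a-l.$$

As $\Psi$ is concave, this minimum is attained at a corner. The corners are:

- (i) $a=a_0$ and $l=(1-a_0)/2$;
- (ii) $a=a_1$ and $l=(1-a_1)/2$;
- (iii) $a=a_0$ and $l=\max\{p,1-2a_0\}$;
- (iv) $a=a_1$ and $l=\max\{p,1-2a_1\}$;
- (v) $a=(1-p)/2$ and $l=p$, which occurs only when $a_0<(1-p)/2<a_1$.

### The values at the corners

The table gives $10^4\,\Psi$ at each corner, rounded down. Every entry is obtained by direct substitution, using (9).

| Range | $[p,q]$ | Set | (i) | (ii) | (iii) | (iv) | (v) |
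|---|---|---|---|---|---|---|---|
| I | $[0.2,\,1/3]$ | 1 | 36 | 87 | 36 | 5 | – |
| I | $[0,\,0.2]$ | 2 | 6 | 103 | 6 | 6 | – |
| II | $[0.2,\,1/3]$ | 1 | 73 | 81 | 53 | 70 | – |
| II | $[0.11,\,0.2]$ | 2 | 80 | 116 | 92 | 16 | 12 |
| II | $[0,\,0.11]$ | 3 | 42 | 129 | 114 | 79 | – |
| III | $[0.2,\,1/3]$ | 1 | 53 | 32 | 53 | 33 | – |
| III | $[0.11,\,0.2]$ | 2 | 70 | 68 | 28 | 31 | – |
| III | $[0.05,\,0.11]$ | 3 | 49 | 84 | 100 | 21 | 8 |
| III | $[0,\,0.05]$ | 4 | 42 | 138 | 270 | 57 | – |

For example, the smallest entry is corner (iv) of the first row, where $(a,h,l)=(0.4,0.4,0.2)$. There $G(0.4)>-0.010856$ and $G(0.2)>0.016722$, so
$$\Psi=1.8\,G(0.4)+1.2\,G(0.2)>0.00052.$$

In every case, the integrand in (13) is at least $5\cdot10^{-4}$. This contradicts (13), and completes the proofs of Proposition 2 and Theorem 1. ∎
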